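\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
{\theoremstyle{definition}\newtheorem{remark}[theorem]{Remark}}
{\theoremstyle{definition}\newtheorem{question}[theorem]{Question}}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}

\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\K{{\mathbb K}}
\def\nn{{\mathcal N}}
\def\sss{{\mathcal S}}
\def\ii{{\mathcal I}}
\def\epsilon{\varepsilon}
\def\kappa{\varkappa}
\def\leq{\leqslant}
\def\geq{\geqslant}

\title{On affine flows all of whose orbits are dense}
\author{Claude}
\date{Autonomous unpublished manuscript}



\begin{document}

\maketitle

\begin{abstract}
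We show that there are a trace class operator $A$ on $\ell_2$ and a
vector $u$ such that every solution of the equation $x'=Ax+u$ has
dense range. Each time-$s$ map with $s\neq0$ is then an affine
homeomorphism all of whose orbits are dense. This behaviour is
generic, and it occurs on every separable Banach space containing
uniformly complemented copies of $\ell_p^n$, including a space on
which every operator has an invariant subspace. On an arbitrary
separable infinite dimensional Banach space it occurs once the
solutions are divided by an arbitrarily small power of $t$.
\end{abstract}

\small \noindent{\bf MSC:} \ \ 47A16, 47A15, 37B05

\noindent{\bf Keywords:} \ \ Affine semigroups, minimal flows,
hypercyclic semigroups, supercyclic semigroups, invariant subset
problem \normalsize

\section{Introduction}

Banach spaces are taken over $\K$, which stands for $\R$ or $\C$. We
write $\N$ for the positive integers, $L(X,Y)$ for the bounded linear
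operators from $X$ to $Y$, $L(X)$ for $L(X,X)$ and $X'$ for the dual
of $X$. The nuclear norm of an operator $A$ is denoted by $\nu(A)$; on
a Hilbert space this is the trace class norm. For $A\in L(X)$ and
$x\in X$, let $[x]_A$ be the closed linear span of $x,Ax,A^2x,\dots$
The vector $x$ is {\it cyclic} for $A$ if $[x]_A=X$. A point is {\it
universal} for a family of self-maps of $X$ if its images under these
maps form a dense set. When we speak of a single map, the family of its
non-negative powers is meant. A map or a family is {\it minimal} if
every point is universal for it. Universal points of linear operators
and of linear semigroups are called {\it hypercyclic vectors}. A vector
is {\it supercyclic} if the scalar multiples of its images form a dense
set. An {\it affine} map is a bounded linear operator followed by a
translation. Given $A\in L(X)$ and $u\in X$, the solutions of the
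equation $x'=Ax+u$ are the curves $t\mapsto T_tx$, where
\begin{equation}\label{flow}
T_tx=e^{tA}x+\int_0^te^{sA}u\,ds\qquad(t\in\R,\ x\in X).
\end{equation}
The maps $T_t$ form a jointly continuous group of affine
homeomorphisms, which we call the {\it affine flow} of the pair
$(A,u)$. Finally, we say that $X$ {\it satisfies} (U) if it contains
uniformly complemented copies of the spaces $\ell_p^n$:
\begin{itemize}
\item[(U)] there are $p\in[1,\infty]$ and $\kappa\geq1$ such that for
each $n\in\N$ one can find $J\in L(\ell_p^n,X)$ and $Q\in
L(X,\ell_p^n)$ with $QJ=I$, $\|J\|\leq1$ and $\|Q\|\leq\kappa$.
\end{itemize}

Conejero, M\"uller and Peris \cite{cmp} proved that a hypercyclic
vector of a strongly continuous linear semigroup is hypercyclic for
each member of the semigroup other than $T_0$. Shkarin \cite{sh1}
proved the same for supercyclic vectors on complex spaces. The delicate
case is that of a semigroup with an invariant closed hyperplane. After
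rescaling, such a semigroup acts by affine maps on a parallel affine
hyperplane, and this led to the following result
\cite[Theorem~1.3]{sh1}.

\begin{thma} If a point of a real or complex topological vector space
is universal for a jointly continuous semigroup $\{T_t\}_{t\geq0}$ of
affine maps, then it is universal for $T_s$ for every $s>0$.
\end{thma}

We ask how large the set of universal points can be. For linear maps
this is the invariant subset problem, out of which the study of
hypercyclicity grew; see \cite{bm}. It was first solved by Read
\cite{read}.

\begin{thmb} There is an operator on $\ell_1$ for which every non-zero
vector is hypercyclic.
\end{thmb}

Grivaux and Roginskaya \cite{gr} adapted a part of Read's construction
to Hilbert space.

\begin{thmc} There is an operator on $\ell_2$ whose non-hypercyclic
vectors lie in a countable union of closed hyperplanes. There is also a
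hypercyclic operator on $\ell_2$ for which the closure of every orbit
is a linear subspace.
\end{thmc}

A Hilbert space operator without non-trivial closed invariant subspaces
has been announced very recently \cite{cl}; see \cite{conv} for this
and for the related questions on invariant closed sets. We make no use
of these results.

The linear problem has two obstructions that no construction can
remove. The origin is always a fixed point. Moreover, compact operators
have invariant subspaces \cite{as}, so a compact perturbation of the
identity cannot have the property in Theorem~B, and on the space of
Argyros and Haydon \cite{ah} no operator has it. We show that both
obstructions disappear for affine maps.

\begin{theorem}\label{main} Let $X$ be a separable Banach space
satisfying {\rm(U)}, for instance $X=\ell_2$. Then there are a nuclear
quasinilpotent operator $A\in L(X)$ and $u\in X$ such that the affine
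flow of $(A,u)$ has the following property: for every $x\in X$, both
$\{T_tx:t\geq0\}$ and $\{T_tx:t\leq0\}$ are dense in $X$. Moreover,
each $T_s$ with $s\neq0$ is a minimal affine homeomorphism of $X$.
\end{theorem}

Condition (U) is mild. It plainly holds for $\ell_p$, $c_0$, $L_p[0,1]$
and $C[0,1]$. It holds for all infinite dimensional spaces with an
unconditional basis or with local unconditional structure
\cite{tz,jt}, and for all infinite dimensional spaces of non-trivial
type, in particular for the uniformly convex ones \cite{pi1}. It also
holds for the Argyros--Haydon space, which is an ${\mathcal
L}_\infty$-space. The first space failing (U) was constructed by Pisier
\cite{pi2}.

Minimal dynamical systems on $\ell_2$ were obtained by Fathi \cite{fa},
who used infinite dimensional topology and produced homeomorphisms with
no further regularity. In the opposite direction, Cornulier, Tessera
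and Valette \cite{ctv} proved that a finitely generated nilpotent group
of affine {\it isometries} of an infinite dimensional Hilbert space
never has a dense orbit. To our knowledge, no minimal affine map on a
non-zero Banach space has been constructed before.

The flows in Theorem~\ref{main} turn out to be typical. Let $\nn$ be
the closure of the set of finite rank nilpotent operators on $X$, taken
either in the nuclear norm or in the operator norm, and equipped with
the corresponding metric. All statements below hold for both choices.
The space $\nn$ is complete and consists of compact quasinilpotent
operators. For a complex Hilbert space and the operator norm, it
consists of all such operators \cite{he}.

\begin{theorem}\label{gen} Let $X$ be a separable infinite dimensional
Banach space, $\Theta\subseteq\R\setminus\{0\}$ be an unbounded set and
$0\leq\epsilon<1$. If $\epsilon=0$, assume that $X$ satisfies {\rm(U)}.
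Then for all $(A,u)$ in a dense $G_\delta$-subset of $\nn\times X$, the
set
$$
\{|t|^{-\epsilon}T_tx:t\in\Theta\}
$$
is dense in $X$ for every $x\in X$.
\end{theorem}

The case $\epsilon>0$ needs no geometric assumption and has the
following consequence.

\begin{corollary}\label{conv} Every separable infinite dimensional
Banach space $X$ carries an affine homeomorphism $x\mapsto x+Kx+w$ with
$K$ nuclear whose only invariant closed convex sets are $\varnothing$
and $X$.
\end{corollary}

Returning to linear semigroups, we obtain the following result. Its
first part is optimal by Remark~\ref{opt}. Its second part carries the
first assertion of Theorem~C over to nuclear perturbations of the
identity, to flows and to all spaces satisfying (U).

\begin{theorem}\label{lin} Let $X$ be a separable Banach space
satisfying {\rm(U)}.
\begin{itemize}\itemsep=-2pt
\item[\rm(1)] For every closed hyperplane $H$ of $X$ there is a nuclear
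quasinilpotent $B\in L(X)$ such that, for each $s\neq0$, the set of
supercyclic vectors of $e^{sB}$ is exactly $X\setminus H$.
\item[\rm(2)] For all $A$ in a dense $G_\delta$-subset of $\nn$, the
closure of each orbit $\{e^{tA}x:t\geq0\}$ is the affine subspace
$x+[Ax]_A$, and for each $s\neq0$ the non-hypercyclic vectors of
$e^{sA}$ lie in a countable union of closed hyperplanes.
\end{itemize}
\end{theorem}

The proof has two halves. For a generic pair, the velocity $Ax+u$ is
cyclic for $A$ at every point $x$. Also for a generic pair, the flow
approximates pointwise all the maps $x\mapsto x+q(A)(Ax+u)$, where $q$
is a polynomial. The second half is the main one. We perturb a
nilpotent matrix so that its exponential at a large time $t$ becomes a
prescribed polynomial in it. This creates eigenvalues of size about
$1/t$. We then remove them with the help of additional coordinates on
which the exponential is bounded by an absolute constant.

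Several ideas are borrowed. Making the powers of an operator imitate
polynomials while they stay bounded on the remaining coordinates is
Read's idea, isolated in \cite{gr}. Replacing $z^n$ by a polynomial
whose zeros solve an exponential equation near the origin comes from
Shkarin's construction of chaotic Banach algebras \cite{sh2}. Baire
category in the closure of the finite rank nilpotent operators is used
for hypercyclicity in \cite{sh3}. Moving eigenvalues by attaching long
shifts is a standard device in nilpotent approximation \cite{he}.

\section{Nilpotent matrices with an almost reducing eigenvalue}

All matrices in this section are complex. For a rectangular matrix $B$,
let $\|B\|_*$ be the largest of the $\ell_1$-norms of its rows and
columns. This norm is submultiplicative and dominates the operator norm
of $B$ between $\ell_p$-spaces for every $p\in[1,\infty]$. The norm of
a block diagonal matrix is the largest of the norms of its blocks. The
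goal of the section is the following statement.

\begin{proposition}\label{nil} For each $\Lambda\geq1$ there are
$C,a>0$ with the following property. Let $\lambda\in\C$,
$|\lambda|\leq\Lambda$, $|{\rm Re}\,\lambda|\leq1$ and
$0<\delta\leq\frac13$. Then there are $M\leq C(\log\frac1\delta)^a$, an
$M\times M$ matrix $\Gamma$ and a nilpotent $(M+1)\times(M+1)$ matrix
$G$ such that
\begin{gather*}
\|\Gamma\|_*\leq\Lambda+2,\qquad \|e^\Gamma\|_*\leq e^3,\qquad
\|G-\lambda\oplus\Gamma\|_*\leq\delta,\\
\|e^{sG}-e^{s\lambda}\oplus e^{s\Gamma}\|_*\leq e^4\delta\quad
\text{for $0\leq s\leq1$}.
\end{gather*}
\end{proposition}

It is essential that the bound for $e^\Gamma$ depends neither on
$\Lambda$ nor on $\delta$. We move $\lambda$ to the origin in short
steps, each provided by the next lemma.

\begin{lemma}\label{step} Let $c\in\C$, $b\geq1$, $0<\delta\leq1$ and
let $B$ be a $d\times d$ matrix such that $\|B-cI\|_*\leq b$ and all
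eigenvalues of $B$ lie within distance $\frac18$ of $c$. Then there are
a positive integer $m\leq d\log_2(18b)+\log_2\frac1\delta+1$ and a
square matrix
$$
\widetilde B=\begin{pmatrix}B&Y\\ Z&cI+R\end{pmatrix}
$$
of size $d(m+1)$ such that $\widetilde B-cI$ is nilpotent,
$\|Y\|_*\leq\delta$, $\|Z\|_*\leq\delta$ and $\|R\|_*\leq2$.
\end{lemma}

\begin{proof} We may assume that $c=0$. Choose a unitary $U$ for which
$U^*BU$ is upper triangular. The diagonal entries of this matrix have
modulus at most $\frac18$, and the other entries have modulus at most
$b$. Put $\rho=\frac1{9b}$, $V=U\,{\rm diag}(1,\rho,\dots,\rho^{d-1})$
and $S=V^{-1}BV$. Then
$$
\|S\|_*\leq\frac18+\frac{b\rho}{1-\rho}\leq\frac14.
$$
Since $\|U\|_*=\|U^*\|_*\leq\sqrt d$, both $\|V\|_*$ and $\|V^{-1}\|_*$
are at most $\gamma=(18b)^d$. Let $m=\lceil\log_2(\gamma/\delta)\rceil$.

Consider the space of $\C^d$-valued polynomials in $z$ modulo
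$z^{m+1}$. Each of its elements has a unique representation
$$
v_0+\sum_{j=1}^mz^{j-1}(z-S)v_j,\qquad v_0,\dots,v_m\in\C^d.
$$
Let $L=(L_{ij})_{i,j=0}^m$ be the block matrix of multiplication by $z$
in these coordinates. Clearly $L$ is nilpotent. We have
$zv=Sv+(z-S)v$ and, modulo $z^{m+1}$,
$$
z^m(z-S)v=-z^mSv=-S^{m+1}v-\sum_{j=1}^mz^{j-1}(z-S)S^{m+1-j}v.
$$
Hence the only non-zero blocks of $L$ are
$$
L_{00}=S,\qquad L_{j+1,j}=I\ \ (0\leq j<m),\qquad
L_{jm}=-S^{m+1-j}\ \ (0\leq j\leq m).
$$
Put $\widetilde B=DLD^{-1}$, where $D={\rm
diag}(\frac\gamma\delta V,I,\dots,I)$. The upper left block of
$\widetilde B$ is $B$. The only non-zero block of $Z$ is
$\frac\delta\gamma V^{-1}$, and the only non-zero block of $Y$ is
$-\frac\gamma\delta VS^{m+1}$. Thus $\|Z\|_*\leq\delta$ and
$\|Y\|_*\leq\gamma^24^{-m-1}/\delta\leq\delta$. Finally,
$R=(L_{ij})_{i,j=1}^m$ satisfies
$\|R\|_*\leq1+\sum_{j\geq1}4^{-j}\leq2$.
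\end{proof}

\begin{proof}[Proof of Proposition~$\ref{nil}$] Put
$k=\lceil8\Lambda\rceil$ and $c_j=(1-\frac jk)\lambda$ for $0\leq j\leq
k$, so that $|c_j-c_{j-1}|\leq\frac18$. Start with the $1\times1$
matrix $B_0=(\lambda)$. For $j=1,\dots,k$, let $B_j$ be obtained from
$B_{j-1}$ by Lemma~\ref{step}, applied with $c=c_j$, with
$b=2\Lambda+3$ and with $\delta/k$ in place of $\delta$. By induction,
$c_j$ is the only eigenvalue of $B_j$ and
$$
\|B_j-\lambda\oplus(c_1I+R_1)\oplus\dots\oplus(c_jI+R_j)\|_*\leq
\frac{j\delta}k,\qquad\text{where $\|R_i\|_*\leq2$}.
$$
In particular $\|B_j\|_*\leq\Lambda+3$, so the lemma does apply at the
next step.

Set $G=B_k$ and $\Gamma=\bigoplus_{j=1}^k(c_jI+R_j)$. Since $c_k=0$,
the matrix $G$ is nilpotent. The bounds for $\Gamma$ and
$G-\lambda\oplus\Gamma$ are clear. The matrices
$G_0=\lambda\oplus\Gamma$ and $G$ differ by at most $2$ and $3$,
respectively, from a diagonal matrix whose entries have real part at
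most $1$. The Lie product formula gives $\|e^{sG_0}\|_*\leq e^{3s}$ and
$\|e^{sG}\|_*\leq e^{4s}$ for $s\geq0$. This yields the bound for
$e^\Gamma$, and the last estimate follows from the identity
$$
e^{sG}-e^{sG_0}=\int_0^se^{(s-\sigma)G}(G-G_0)e^{\sigma G_0}\,d\sigma.
$$
It remains to count dimensions. If $d_j$ is the size of $B_j$, then
Lemma~\ref{step} gives $d_j\leq C_1d_{j-1}^2\log\frac1\delta$, where
$C_1\geq1$ depends only on $\Lambda$. Since $d_0=1$, we get $M<d_k\leq
(C_1\log\frac1\delta)^{2^k}$.
\end{proof}

\section{Exponentials versus polynomials of a nilpotent operator}

In this section $X$ is an infinite dimensional Banach space. We first
find room in $X$ for the additional coordinates. This is the only place
where (U) enters.

\begin{lemma}\label{room} Let $P\in L(X)$ be a finite rank projection,
$d\in\N$ and $p\in[1,\infty]$. Then there are $J\in L(\ell_p^d,X)$ and
$Q\in L(X,\ell_p^d)$ such that
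\begin{equation}\label{JQ}
QJ=I,\qquad PJ=0,\qquad QP=0,
\end{equation}
$\|J\|\leq d$ and $\|Q\|\leq d\|I-P\|$. If $X$ satisfies {\rm(U)} with
this $p$ and a constant $\kappa$, then $(\ref{JQ})$ can be achieved
with $\|J\|\leq3$ and $\|Q\|\leq4\kappa$.
\end{lemma}

\begin{proof} By Auerbach's lemma and the Hahn--Banach theorem, there
are unit vectors $x_1,\dots,x_d\in\ker P$ and norm one functionals
$f_1,\dots,f_d\in X'$ biorthogonal to them. The operators
$J\xi=\sum\xi_ix_i$ and $Qx=(f_i(x-Px))_{i=1}^d$ prove the first
assertion.

Assume (U) and fix $\eta>0$. For $N\in\N$, take $J_0\in L(\ell_p^N,X)$
and $Q_0\in L(X,\ell_p^N)$ as in (U). Let $e_i$ and $e_i^*$ be the
standard basis vectors and the coordinate functionals. The pairs
$(PJ_0e_i,\,e_i^*Q_0P)$ lie in a bounded subset of the finite
dimensional space $P(X)\times\{f\circ P:f\in X'\}$, and this subset
does not depend on $N$. So for large $N$ there are $2d$ distinct
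indices $a_1,b_1,\dots,a_d,b_d$ for which the corresponding pairs are
within $\eta$ of each other in both coordinates. Define $J_1\in
L(\ell_p^d,X)$ and $Q_1\in L(X,\ell_p^d)$ by
$$
J_1e_i=J_0(e_{a_i}-e_{b_i}),\qquad
e_i^*Q_1=\tfrac12(e_{a_i}^*-e_{b_i}^*)Q_0.
$$
Then $Q_1J_1=I$, $\|J_1\|\leq2$, $\|Q_1\|\leq\kappa$, $\|PJ_1\|\leq
d\eta$ and $\|Q_1P\|\leq d\eta$. Put $J=(I-P)J_1$ and $Q_2=Q_1(I-P)$,
so that $Q_2J=I-Q_1PJ_1$. If $\eta$ is small enough, then $\|J\|\leq3$,
$\|Q_2\|\leq2\kappa$ and $\|I-Q_2J\|\leq\frac12$. It remains to take
$Q=(Q_2J)^{-1}Q_2$.
\end{proof}

Let $E\subset X$ be a subspace of positive even dimension $n$. We call
a pair $(A,u)\in L(X)\times X$ {\it elementary over} $E$ if $A=PAP$ for
some bounded projection $P$ onto $E$, $A^n=0$, and the vectors
$u,Au,\dots,A^{n-1}u$ form a basis of $E$.

\begin{lemma}\label{elem} Let $F$ be a finite dimensional subspace of
$X$. The pairs that are elementary over a subspace containing $F$ form
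a dense subset of $\nn\times X$.
\end{lemma}

\begin{proof} It is enough to approximate a pair $(A_0,u_0)$ in which
$A_0$ is nilpotent of finite rank. Choose a subspace $E$ of positive
even dimension $n$ that contains $F$, $u_0$ and $A_0(X)$ and satisfies
$E+\ker A_0=X$. Then $E$ has a closed complement contained in $\ker
A_0$. The projection $P$ onto $E$ along this complement satisfies
$A_0=PA_0P$. Take a Jordan basis $e_1,\dots,e_n$ for $A_0|_E$, so that
$A_0e_n=0$ and $A_0e_j=w_je_{j+1}$ with $w_j\in\{0,1\}$ for $j<n$.
Replace the vanishing $w_j$ by small non-zero numbers, keeping the
operator equal to zero on $\ker P$. Then perturb $u_0$ inside $E$ to
make its first coordinate non-zero. The new pair is elementary over $E$
and is as close to $(A_0,u_0)$ as we wish.
\end{proof}

The next proposition is the core of the paper.

\begin{proposition}\label{key} Let $0\leq\epsilon<1$ and, if
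$\epsilon=0$, assume that $X$ satisfies {\rm(U)}. There is a constant
$C_0$, depending only on $X$, with the following property. Let $(A,u)$
be elementary over $E$ and $q\in\K[z]$. Then for all real $t$ with
$|t|$ large enough there are a finite rank nilpotent operator $A_t\in
L(X)$ and $W_t\in L(X)$ such that $\|W_t\|\leq C_0$, $W_t|_E=0$ and, as
$|t|\to\infty$,
\begin{gather}
\nu(A_t-A)\to0,\label{k1}\\
\bigl\||t|^{-\epsilon}(e^{tA_t}-I)-Aq(A)-W_t\bigr\|\to0,\label{k2}\\
|t|^{-\epsilon}\int_0^te^{sA_t}u\,ds\to q(A)u.\label{k3}
\end{gather}
\end{proposition}

\begin{proof} Let $\dim E=n=2r$ and let $P$ be the projection in the
definition of an elementary pair. If $\epsilon=0$, take $p$ and
$\kappa$ from (U); otherwise take $p=2$. Every space $\C^d$ below
carries the $\ell_p$-norm and is regarded as a space over $\K$. The
letter $C$ denotes constants independent of $t$, and $|t|$ is always
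assumed to be large.

\smallskip\noindent{\bf Step 1: a perturbation on $E$.} As
$|t|\to\infty$, the entire functions
$$
h_t(\zeta)=e^\zeta-1-|t|^\epsilon\,\frac\zeta t\,q\Bigl(\frac\zeta t\Bigr)
$$
converge locally uniformly to $e^\zeta-1$. By Rouch\'e's theorem, $h_t$
has exactly one zero $\lambda_j$ in the disk $|\zeta-2\pi ij|<1$ for
each $j=\pm1,\dots,\pm r$. If $\K=\R$, then
$\lambda_{-j}=\overline{\lambda_j}$. Put $z_j=\lambda_j/t$ and
$m_t(z)=\prod_j(z-z_j)$. Then $m_t\in\K[z]$ has degree $n$, and its
coefficients converge to those of $z^n$.

Identify $E$ with the space of polynomials of degree less than $n$ by
means of the map $f\mapsto f(A)u$. Then $A|_E$ is multiplication by $z$
modulo $z^n$. Let $B_t\in L(E)$ be multiplication by $z$ modulo $m_t$.
Clearly $B_t\to A|_E$. The entire function
$|t|^{-\epsilon}(e^{tz}-1)/z-q(z)$ vanishes at all zeros of $m_t$.
These zeros are simple and $m_t(B_t)=0$. Therefore
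\begin{equation}\label{exact}
|t|^{-\epsilon}\int_0^te^{sB_t}\,ds=q(B_t)\qquad\text{and}\qquad
|t|^{-\epsilon}(e^{tB_t}-I)=B_tq(B_t).
\end{equation}

Let $\ii=\{\pm1,\dots,\pm r\}$ if $\K=\C$ and $\ii=\{1,\dots,r\}$ if
$\K=\R$. In both cases
$$
U_t:E\to\C^\ii,\qquad U_t(f(A)u)=(f(z_j))_{j\in\ii}\quad(\deg f<n)
$$
is a $\K$-linear isomorphism, and $tB_t=U_t^{-1}DU_t$, where $D={\rm
diag}(\lambda_j)_{j\in\ii}$. We have $|z_j|\leq1$ and $|z_j-z_k|\geq
1/|t|$ for $j\neq k$. Hence the Lagrange interpolation formula gives
\begin{equation}\label{U}
\|U_t\|\leq C,\qquad\|U_t^{-1}\|\leq C|t|^{n-1}.
\end{equation}

\smallskip\noindent{\bf Step 2: restoring nilpotency.} Apply
Proposition~\ref{nil} to each $\lambda_j$, $j\in\ii$, with
$\Lambda=2\pi r+1$ and $\delta=|t|^{-n-1}$. Take the direct sum of the
resulting matrices and reorder the coordinates. We obtain $M\leq
C(\log|t|)^a$ with $a$ independent of $t$, a matrix $\Gamma$ on $\C^M$
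and a nilpotent matrix $G$ on $\C^\ii\oplus\C^M$ such that
\begin{equation}\label{G}
\begin{gathered}
\|\Gamma\|\leq C,\qquad\|e^\Gamma\|\leq e^3,\qquad
\|G-D\oplus\Gamma\|\leq\delta,\\
\|e^{sG}-e^{sD}\oplus e^{s\Gamma}\|\leq e^4\delta\quad(0\leq s\leq1).
\end{gathered}
\end{equation}
If $\K=\R$, the natural map between $\C^M$ and the real space
$\ell_p^{2M}$ has norm at most $2$ in both directions. So in either
case Lemma~\ref{room} provides $J\in L(\C^M,X)$ and $Q\in L(X,\C^M)$
satisfying (\ref{JQ}) and
\begin{equation}\label{JQ2}
\|J\|+\|Q\|\leq CM,\qquad\text{and moreover}\quad
\|J\|\,\|Q\|\leq48\kappa\ \ \text{if $\epsilon=0$}.
\end{equation}
Define $\alpha:X\to\C^\ii\oplus\C^M$ and $\beta:\C^\ii\oplus\C^M\to X$
by
$$
\alpha x=(U_tPx,Qx),\qquad\beta(v,w)=U_t^{-1}v+Jw.
$$
By (\ref{JQ}), $\alpha\beta=I$. By (\ref{U}) and (\ref{JQ2}),
$\|\alpha\|\,\|\beta\|\leq CM^2|t|^{n-1}\leq|t|^{n-1/2}$. We set
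$$
A_t=t^{-1}\beta G\alpha,\qquad W_t=|t|^{-\epsilon}J(e^\Gamma-I)Q.
$$
The operator $A_t$ has finite rank, and it is nilpotent because
$\alpha\beta=I$. Since $QP=0$, we have $W_t|_E=0$. If $\epsilon=0$,
then $\|W_t\|\leq48\kappa(e^3+1)$. If $\epsilon>0$, then $\|W_t\|\leq
CM^2|t|^{-\epsilon}\leq1$. This gives the constant $C_0$.

\smallskip\noindent{\bf Step 3: the estimates.} We have
$$
A_t-A=(B_t-A|_E)P+t^{-1}J\Gamma Q+t^{-1}\beta(G-D\oplus\Gamma)\alpha.
$$
The nuclear norm of an operator on a $d$-dimensional normed space is at
most $d$ times its operator norm. Hence
$$
\nu(A_t-A)\leq C\|B_t-A|_E\|+CM^3|t|^{-1}+C(n+M)|t|^{-5/2}\to0,
$$
which is (\ref{k1}). Next, $\alpha\beta=I$ implies that
$e^{stA_t}=I+\beta(e^{sG}-I)\alpha$. By (\ref{G}), for $0\leq s\leq1$,
\begin{equation}\label{exp}
\bigl\|e^{stA_t}-I-(e^{stB_t}-I)P-J(e^{s\Gamma}-I)Q\bigr\|\leq
e^4|t|^{-3/2}.
\end{equation}
Take $s=1$, multiply by $|t|^{-\epsilon}$ and use (\ref{exact}). Since
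$B_tq(B_t)P\to Aq(A)$, we obtain (\ref{k2}). Finally, $Pu=u$ and
$Qu=0$, so (\ref{exp}) gives $\|e^{stA_t}u-e^{stB_t}u\|\leq
C|t|^{-3/2}$ for $0\leq s\leq1$. Integrating and using (\ref{exact})
again, we get
$$
\Bigl\||t|^{-\epsilon}\int_0^te^{sA_t}u\,ds-q(B_t)u\Bigr\|\leq
C|t|^{-1/2}.
$$
Since $q(B_t)u\to q(A)u$, this proves (\ref{k3}).
\end{proof}

\section{Generic affine flows}

From now on $X$ is separable and infinite dimensional. We say that a
property holds for a {\it generic} pair if it holds on a dense
$G_\delta$-subset of the complete metric space $\nn\times X$. Let
$\mathcal Q$ be the set of polynomials with coefficients in a fixed
countable dense subset of $\K$ containing $0$.

\begin{lemma}\label{poly} Let $\Theta$ and $\epsilon$ be as in
Theorem~$\ref{gen}$, with {\rm(U)} assumed if $\epsilon=0$. For a
generic pair $(A,u)$ and each $q\in\mathcal Q$, there is a sequence
$t_k\in\Theta$ such that $|t_k|\to\infty$ and, for every $x\in X$,
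\begin{align}
|t_k|^{-\epsilon}(e^{t_kA}x-x)&\to q(A)Ax,\label{p1}\\
|t_k|^{-\epsilon}(T_{t_k}x-x)&\to q(A)(Ax+u).\label{p2}
\end{align}
\end{lemma}

\begin{proof} Fix an increasing sequence of finite dimensional
subspaces $F_k$ whose union is dense in $X$. Let $C_0$ be the constant
from Proposition~\ref{key}. For $q\in\mathcal Q$ and $k\in\N$, let
$O_{q,k}$ be the set of pairs $(A,u)\in\nn\times X$ for which there are
$t\in\Theta$ and $W\in L(X)$ satisfying $|t|>k$, $\|W\|\leq C_0$,
$W|_{F_k}=0$ and
$$
\bigl\||t|^{-\epsilon}(e^{tA}-I)-Aq(A)-W\bigr\|<\frac1k,\qquad
\Bigl\||t|^{-\epsilon}\int_0^te^{sA}u\,ds-q(A)u\Bigr\|<\frac1k.
$$
For fixed $t$ and $W$, both norms depend continuously on $(A,u)$. Hence
$O_{q,k}$ is open.

Suppose that $(A,u)$ is elementary over a subspace containing $F_k$,
and let $A_t$ be given by Proposition~\ref{key}. Since $A_t\to A$, we
may replace $Aq(A)$ by $A_tq(A_t)$ in (\ref{k2}) and $q(A)u$ by
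$q(A_t)u$ in (\ref{k3}). Thus $(A_t,u)\in O_{q,k}$ whenever
$t\in\Theta$ and $|t|$ is large enough. As $\Theta$ is unbounded,
$(A,u)$ lies in the closure of $O_{q,k}$. By Lemma~\ref{elem},
$O_{q,k}$ is dense.

Now let $(A,u)$ belong to all the sets $O_{q,k}$. Fix $q$, and let
$t_k$ and $W_k$ witness that $(A,u)\in O_{q,k}$. For every $x\in X$ we
have $\|W_kx\|\leq C_0\,{\rm dist}(x,F_k)\to0$. The first inequality
above now gives (\ref{p1}). Together with the second one and
(\ref{flow}), it gives (\ref{p2}).
\end{proof}

The other half of the argument does not require (U).

\begin{lemma}\label{cyc} For a generic pair $(A,u)$,
\begin{itemize}\itemsep=-2pt
\item[\rm(a)] $Ax+u$ is a cyclic vector of $A$ for every $x\in X$;
\item[\rm(b)] the subspaces $[Ax]_A$, $x\in X$, are totally ordered by
inclusion.
\end{itemize}
\end{lemma}

\begin{proof} We start with an observation about a pair $(A,u)$ that is
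elementary over $E$. In this case $A(X)=A(E)$, and each non-zero $v\in
E$ has the form $A^jf(A)u$ with $f(0)\neq0$. Since $A$ is nilpotent,
the inverse of $f(A)$ is a polynomial in $A$. Hence $[v]_A=A^j(E)$. In
particular, the subspaces $[v]_A$, $v\in E$, are totally ordered, and
$[v]_A=E$ for each $v\in u+A(E)$.

(a) For $y\in X$ and $k\in\N$, let $V_{y,k}$ be the set of pairs
$(A,u)\in\nn\times X$ for which there is a finite set
$\sss\subset\K[z]$ with
$$
\sup_{\|x\|\leq k}\ \min_{q\in\sss}\|q(A)(Ax+u)-y\|<\frac1k.
$$
For fixed $\sss$, the left-hand side depends continuously on $(A,u)$.
Hence $V_{y,k}$ is open. Let $(A,u)$ be elementary over a subspace $E$
containing $y$. The closure $K$ of $\{Ax+u:\|x\|\leq k\}$ is a compact
subset of $u+A(E)$. By the observation, the open sets
$\{v:\|q(A)v-y\|<\frac1{2k}\}$, $q\in\K[z]$, cover $K$. A finite
subcover shows that $(A,u)\in V_{y,k}$. By Lemma~\ref{elem}, $V_{y,k}$
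is dense. Property (a) holds on the intersection of the sets $V_{y,k}$
over all $k\in\N$ and all $y$ in a countable dense subset of $X$.

(b) Let $V_k$ be the set of pairs $(A,u)\in\nn\times X$ for which there
is a finite set $\sss\subset\K[z]$ with
$$
\sup_{\|x\|,\|y\|\leq k}\ \min_{q\in\sss}\ \min\bigl\{\|q(A)Ax-Ay\|,\,
\|q(A)Ay-Ax\|\bigr\}<\frac1k.
$$
This set is open. It contains all elementary pairs, by the observation
and the compactness of the closure of $\{(Ax,Ay):\|x\|,\|y\|\leq k\}$
in $E\times E$. So it is dense. Let $(A,u)$ belong to every $V_k$ and
let $x,y\in X$. For all large $k$, either ${\rm
dist}(Ay,[Ax]_A)<\frac1k$ or ${\rm dist}(Ax,[Ay]_A)<\frac1k$. One of
the two alternatives occurs for infinitely many $k$. Hence
$Ay\in[Ax]_A$ or $Ax\in[Ay]_A$, which proves (b).
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~$\ref{gen}$] Let $(A,u)$ satisfy the
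conclusions of Lemmas~\ref{poly} and~\ref{cyc}, and let $x\in X$. By
Lemma~\ref{cyc}(a), the set $\{q(A)(Ax+u):q\in\mathcal Q\}$ is dense in
$X$. By (\ref{p2}), the closure of $\{|t|^{-\epsilon}T_tx:t\in\Theta\}$
contains this set if $\epsilon>0$, and contains its translate by $x$ if
$\epsilon=0$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{main}$] Let $\nn$ be the closure
in the nuclear norm. Apply Theorem~\ref{gen} with $\epsilon=0$ to
$\Theta=(0,\infty)$ and to $\Theta=(-\infty,0)$. Any pair in the
intersection of the two dense $G_\delta$-sets satisfies the first
assertion. The second one follows from Theorem~A, applied to the
semigroups $\{T_t\}_{t\geq0}$ and $\{T_{-t}\}_{t\geq0}$.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{conv}$] Again use the nuclear
norm. Take a pair satisfying Lemma~\ref{cyc} and Lemma~\ref{poly} with
$\Theta=\N$ and $\epsilon=\frac12$. The linear part of $T_1$ is
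$e^A=I+K$ with $K$ nuclear. Let $\Omega$ be a closed convex set with
$T_1(\Omega)\subseteq\Omega$, and let $x\in\Omega$. Then $\Omega$
contains the points $x+n^{-1/2}(T_nx-x)$, $n\in\N$. By (\ref{p2}) and
Lemma~\ref{cyc}(a), these points are dense in $X$. Hence $\Omega=X$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{lin}$] (1) Lemma~\ref{room},
applied to a rank one projection with kernel $H$, shows that $H$
satisfies (U). Let $A\in L(H)$ and $u\in H$ be given by
Theorem~\ref{main}. Fix $e\in X\setminus H$ and define
$$
B(ce+h)=cu+Ah\qquad(c\in\K,\ h\in H).
$$
Then $B$ is nuclear, and it is quasinilpotent because $B^{n+1}=A^nB$.
Solving the equation $y'=By$, we see that $e^{tB}(e+h)=e+T_th$. Thus
for $s\neq0$, the $e^{sB}$-orbit of each point of $e+H$ is dense in
$e+H$. Every vector outside $H$ is a non-zero multiple of such a point,
and the multiples of the points of $e+H$ are dense in $X$. Hence every
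vector outside $H$ is supercyclic for $e^{sB}$. Vectors of the
invariant hyperplane $H$ are not supercyclic.

(2) By the Kuratowski--Ulam theorem, for all $A$ in a dense
$G_\delta$-subset of $\nn$ there is $u\in X$ such that $(A,u)$
satisfies Lemma~\ref{cyc} and also Lemma~\ref{poly} with $\epsilon=0$,
both for $\Theta=(0,\infty)$ and for $\Theta=(-\infty,0)$. Fix such a
pair. Since $e^{tA}x-x\in[Ax]_A$, relation (\ref{p1}) shows that both
half-orbits of $x$ under $\{e^{tA}\}$ have closure $x+[Ax]_A$. By
Theorem~A, for each $s\neq0$ the set of non-hypercyclic vectors of
$e^{sA}$ is
$$
N=\{x\in X:[Ax]_A\neq X\}.
$$

The operator $A$ has dense range. Indeed, if $f\in X'$ and $f\circ
A=0$, then $f(T_t0)=tf(u)$. Since $\{T_t0:t>0\}$ is dense, this forces
$f=0$. It follows that for each $x\in N$, the closed subspace
$L_x=A^{-1}([Ax]_A)$ is proper.

Let $\{x_j:j\in\N\}$ be a dense subset of $N$. If
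$N\subseteq\bigcup_jL_{x_j}$, we are done. Otherwise, there is $x\in N$
such that $Ax\notin[Ax_j]_A$ for all $j$. By Lemma~\ref{cyc}(b), $x_j\in
L_x$ for all $j$, and therefore $N\subseteq L_x$. In either case $N$ is
covered by countably many closed hyperplanes.
\end{proof}

\section{Remarks}

\begin{remark}\label{opt} The hyperplane in Theorem~\ref{lin}(1) cannot
be replaced by a smaller subspace. Let $X$ be a complex Banach space,
$B\in L(X)$ be compact, and $Y$ be the closed linear span of the
non-supercyclic vectors of $\{e^{tB}\}_{t\geq0}$. The set of these
vectors is invariant under the semigroup, so $Y$ is invariant under
$B$. Suppose that $\dim X/Y\geq2$. By \cite{as}, the compact operator
induced by $B$ on $X/Y$ has a non-trivial closed invariant subspace.
Its preimage in $X$ is strictly larger than $Y$ and consists of
non-supercyclic vectors, which is absurd. Thus $Y$ has codimension at
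most one.
\end{remark}

\begin{remark} Let $S$ be a hypercyclic operator on a separable Banach
space. It is observed in \cite{sh1} that the map $x\mapsto Sx+w$ is
universal for generic $w$, but need not be universal for all $w$. The
situation with minimality is similar. By Theorem~\ref{gen} and the
Kuratowski--Ulam theorem, if $X$ satisfies (U), then for a generic
$A\in\nn$ the flow of $(A,u)$ is minimal for a generic $u$. However, it
has a fixed point whenever $u$ belongs to the dense subspace $A(X)$.
\end{remark}

Taking $q=0$ and $\epsilon=0$ in Lemma~\ref{poly}, we see that on a
space satisfying (U) a generic flow is {\it rigid}: $T_{t_k}x\to x$ for
all $x\in X$ along a single sequence $t_k\to\infty$. This requires some
assumption on the geometry of $X$. Pisier \cite{pi2} constructed a
separable infinite dimensional Banach space on which every operator
norm limit of finite rank operators is nuclear. By the next proposition
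and the Banach--Steinhaus theorem, Lemma~\ref{poly} with $\epsilon=0$
is false for that space.

\begin{proposition} Let $X$ be a Banach space on which every operator
norm limit of finite rank operators is nuclear. Then
$\|e^{tA}\|\to\infty$ as $|t|\to\infty$ for every non-zero $A\in\nn$.
\end{proposition}

\begin{proof} By the closed graph theorem, $\nu(S)\leq C\|S\|$ for all
limits $S$ of finite rank operators. The operator $S=e^{tA}-I$ is such
a limit, and it is quasinilpotent. Let $\sigma>\nu(S)$ and write
$Sx=\sum_j\sigma_jf_j(x)x_j$, where $\|f_j\|\leq1$, $\|x_j\|\leq1$,
$\sigma_j\geq0$ and $\sum_j\sigma_j\leq\sigma$. Then $S=\beta\alpha$,
where $\alpha:X\to\ell_2$ and $\beta:\ell_2\to X$ are given by
$$
\alpha x=(\sqrt{\sigma_j}f_j(x))_j,\qquad
\beta\xi=\sum_j\sqrt{\sigma_j}\,\xi_jx_j.
$$
We have $\|\alpha\|\,\|\beta\|\leq\sigma$, and $\alpha\beta$ is a
quasinilpotent operator on $\ell_2$ of Hilbert--Schmidt norm at most
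$\sigma$. Carleman's inequality \cite[XI.6.27]{ds} gives
$\|(I+s\alpha\beta)^{-1}\|\leq e^{(1+\sigma^2)/2}$ for $0\leq s\leq1$.
Since
$$
tA=\log(I+S)=\int_0^1S(I+sS)^{-1}\,ds=
\int_0^1\beta(I+s\alpha\beta)^{-1}\alpha\,ds,
$$
we get $|t|\,\|A\|\leq\sigma e^{(1+\sigma^2)/2}$. Hence
$\nu(e^{tA}-I)\to\infty$, and so $\|e^{tA}\|\to\infty$.
\end{proof}

This rules out our method on Pisier's space, but it does not rule out
minimality, since the return times of a minimal flow may depend on the
point. We leave the following question open.

\begin{question} Does every separable infinite dimensional Banach space
carry a minimal affine map?
\end{question}

\end{document}
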